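\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{threethm}{Theorem \ref{thm:three}}
\newtheorem*{topthm}{Theorem \ref{thm:top}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ttimes}{\mathbin{\widetilde{\times}}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Exotic 4-manifolds with one handle of each index}
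\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many pairs of closed smooth 4-manifolds that are homeomorphic but not diffeomorphic, in which both manifolds have exactly one handle of each index. The examples are non-orientable, as they must be. In each pair, one manifold has trisection genus two and the other has trisection genus at most three. We also construct an exotic $S^2\ttimes\RP^2$ of trisection genus three. Along the way, we prove that a non-orientable 4-manifold with one handle of each index is determined up to homeomorphism by its fundamental group, provided that this group has twice odd order.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask how simple the two members of an \emph{exotic pair} can be. By an exotic pair we mean two closed smooth 4-manifolds that are homeomorphic but not diffeomorphic. We measure simplicity by the number of handles in a handle decomposition, and by the genus of a trisection in the sense of Gay and Kirby \cite{GK}.

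The simplest orientable manifolds are rigid. By theorems of Gabai \cite{Gab87} and Gordon--Luecke \cite{GL}, a closed orientable 4-manifold with at most one handle of each index is $S^4$, $\CP^2$, $S^1\times S^3$, or the connected sum of the last two. Meier and Zupan \cite{MZ17} proved that orientable genus two trisections are standard. Closed exotic pairs were trisected, in much larger genus, by Baykur--Saeki \cite{BS} and Lambert-Cole--Meier \cite{LM}, and Takahashi \cite{Tak} found small examples with nonempty boundary. Miller and Naylor \cite{MN} developed trisection diagrams for non-orientable 4-manifolds. They asked whether genus two trisections remain standard there \cite[Question 5.5]{MN}, and suggested that $S^2\ttimes S^1$ has only one nontrivial cosmetic surgery, the one that builds $\RP^4$. We will show that such surgeries are in fact varied enough to produce exotic smooth structures.

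\begin{mainthm}
For every positive integer $n\equiv 7\pmod{16}$, there are closed, non-orientable 4-manifolds $X_n$ and $R_n$ with fundamental group $\Z/2n$ such that:
\begin{enumerate}
\item each has a handle decomposition with exactly one handle of each index;
\item they are homeomorphic, but are not diffeomorphic, even after connected sum with any number of copies of $S^2\times S^2$;
\item $X_n$ has trisection genus two, and $R_n$ has trisection genus at most three;
\item their orientation double covers are diffeomorphic.
\end{enumerate}
\end{mainthm}

\begin{threethm}
For every $g\ge3$, there is an exotic pair with fundamental group $\Z/2$ in which both manifolds have trisection genus $g$. For $g=3$, each of $S^2\ttimes\RP^2$ and $\RP^4\#_{S^1}\RP^4$ belongs to such a pair.
\end{threethm}

The homeomorphisms in Theorem \ref{thm:main} come from the following uniqueness statement.

\begin{topthm}
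Let $n$ be odd. Any two closed, smooth, non-orientable 4-manifolds that have one handle of each index and fundamental group of order $2n$ are homeomorphic.
\end{topthm}

A few comments will place these results.
\begin{enumerate}
\item One 2-handle is the least possible. A closed 4-manifold without 2-handles is $S^4$ or a connected sum of $S^3$-bundles over $S^1$, by \cite{LP} and \cite[Theorem 3.1]{MN}.
\item Exotic non-orientable 4-manifolds go back to Cappell and Shaneson \cite{CS}, with further examples in \cite{FS,Kre,Akb}. The homeomorphism types in Theorem \ref{thm:three} were already known to have exotic smoothings. What is new here is the size of \emph{both} members of a pair. To our knowledge, no exotic pair was known in which both manifolds have a single 2-handle, or both have trisection genus at most three.
\item The genus two trisection of $X_n$ is irreducible, since $\pi_1(X_n)$ is not free, and it is not a trisection of $\RP^4$. It is therefore not standard in the sense of \cite{MN}.
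\item We do not know whether $R_n$ has trisection genus two or three. Thus we do not decide whether both members of an exotic pair can have genus two.
\end{enumerate}

Our manifolds are obtained from an oriented 4-manifold by identifying boundary points under the involution contained in a circle action. This idea is due to Fintushel and Stern \cite{FS}, who applied it to contractible manifolds bounded by Brieskorn spheres. We apply it to rational balls bounded by lens spaces. These balls are related to the solid torus surgeries of Berge \cite{Ber} and Gabai \cite{Gab89}; compare \cite{BBL}. As in \cite{Kre,Sto}, the smooth structures are distinguished by $\Pin^+$ bordism. The proof of Theorem \ref{thm:top} adapts a method of Hambleton and Kreck \cite{HK}. The case $n=1$ is contained in \cite{HKT}, and Torres \cite{Tor} has recently studied the classification problem for $n>1$.

\subsection*{Organization}
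The paper is arranged as follows.
\begin{enumerate}
\item[\S\ref{sec:background}:] We collect the facts we need about trisections and $\Pin^+$ bordism.
\item[\S\ref{sec:top}:] We prove Theorem \ref{thm:top}.
\item[\S\ref{sec:pin}:] We compute the bordism class of a boundary quotient by counting fixed points.
\item[\S\ref{sec:examples}:] We obtain non-orientable trisections from doubly pointed diagrams, and construct $X_n$ and $R_n$.
\item[\S\ref{sec:exotic}:] We prove Theorems \ref{thm:main} and \ref{thm:three}.
\end{enumerate}

\section{Background: trisections and $\Pin^+$ bordism}\label{sec:background}

In this section, we fix terminology and state the results that will be quoted later. Manifolds are smooth and connected, and handlebodies may be non-orientable.

\begin{definition}[\cite{GK,MN}]
A \emph{$(g;k_1,k_2,k_3)$-trisection} of a closed 4-manifold $X$ is a decomposition into 4-dimensional handlebodies of genera $k_1,k_2,k_3$, which meet pairwise in 3-dimensional handlebodies of genus $g$ with a common boundary surface. We write $(g;k)$ if all $k_i$ equal $k$. The \emph{trisection genus} of $X$ is the least possible $g$.
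\end{definition}

The next proposition is due to Gay and Kirby for orientable manifolds. It holds in general by \cite[Theorem 4.5 and Proposition 7.6]{MN}.

\begin{proposition}\label{prop:handles}
Let $X$ be a closed non-orientable 4-manifold.
\begin{enumerate}
\item[(a)] A $(g;k_1,k_2,k_3)$-trisection of $X$ gives a handle decomposition with $1$, $k_1$, $g-k_2$, $k_3$, $1$ handles of index $0,1,2,3,4$.
\item[(b)] Suppose $X$ has one handle of each index, and the exterior of the attaching circle of the 2-handle in $S^2\ttimes S^1$ has a genus $g$ Heegaard splitting. Then $X$ has a $(g;1,g-1,1)$-trisection.
\end{enumerate}
\end{proposition}

For non-orientable $X$ every $k_i$ is positive. Since $\chi(X)=2+g-\sum k_i$, we get
\begin{equation}\label{eq:bound}
g\ge\chi(X)+1 .
\end{equation}

A manifold admits a tangential $\Pin^+$ structure exactly when $w_2=0$. We need two facts from \cite{KT90}. First, $\Omega_4^{\Pin^+}\cong\Z/16$, and the two $\Pin^+$ structures on $\RP^4$ represent $1$ and $-1$. Second, changing a $\Pin^+$ structure by $w_1$ negates its bordism class. So if $X$ is closed and non-orientable, with $w_2=0$ and cyclic fundamental group, its bordism class is a diffeomorphism invariant
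\[\eta(X)\in(\Z/16)/\pm1 .\]
It does not change under connected sum with $S^2\times S^2$.

\begin{theorem}[\cite{HKT}]\label{thm:HKT}
Let $X$ and $X'$ be closed, smooth, non-orientable 4-manifolds with fundamental group $\Z/2$ and $w_2=0$. If $\chi(X)=\chi(X')$ and $\eta(X)\equiv\pm\eta(X')\pmod 8$, then $X$ and $X'$ are homeomorphic.
\end{theorem}

\section{A topological uniqueness theorem}\label{sec:top}

In this section, we classify the manifolds with one handle of each index whose fundamental group has twice odd order.

\begin{theorem}\label{thm:top}
Let $n$ be odd. Any two closed, smooth, non-orientable 4-manifolds that have one handle of each index and fundamental group of order $2n$ are homeomorphic.
\end{theorem}

The proof has two parts. We first build a simple homotopy equivalence cell by cell. As in \cite{HK}, the obstruction on the top cell lies in a quotient of Whitehead's $\Gamma$-group and is detected by intersection forms. We then apply topological surgery.

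\begin{notation}
Let $\pi=\langle t\mid t^{2n}\rangle$, and let $w\colon\pi\to\{\pm1\}$ be the nontrivial homomorphism. Give $\Lambda=\Z[\pi]$ the involution $\bar t=-t^{-1}$. Put $s=t^2$ and $\sigma=t^n$, so that $\pi=\langle s\rangle\times\langle\sigma\rangle$ and $\bar\sigma=-\sigma$. Put
\[M=1+s+\dots+s^{n-1},\qquad N=(1+t)M,\qquad \bar N=(1-t)M,\]
\[R=\Z[s]/(M),\qquad \Omega=\Lambda/(M)=R\oplus\sigma R .\]
Since $\pi$ is cyclic, $K_1(\Lambda)=\Lambda^\times$ \cite{BMS}. Whitehead torsion can therefore be computed by evaluating at the characters $\psi\colon\pi\to\C^\times$. The characters other than $1$ and $w$ factor through $\Omega$ and separate its elements.
\end{notation}

\begin{lemma}\label{lem:cells}
There is a 3-complex $K$, depending only on $n$, with the following property. Every manifold $X$ as in Theorem \ref{thm:top} is simple homotopy equivalent to a complex $K\cup_\theta e^4$ whose universal cover has chain complex
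\[C(u):\qquad \Lambda\xrightarrow{\,1+u\,}\Lambda\xrightarrow{\ \bar N\ }\Lambda\xrightarrow{\ N\ }\Lambda\xrightarrow{\,t-1\,}\Lambda\]
for some generator $u$ of $\pi$. Moreover, $\pi_2(K)\cong\Omega$.
\end{lemma}

\begin{proof}
Let $t$ be the core of the 1-handle. The 2-skeleton is then the presentation complex of $\langle t\mid t^{2n}\rangle$, which gives $d_1$ and $d_2$. The same holds for the dual handle decomposition, possibly with another generator of $\pi$. Taking conjugates and choosing suitable lifts of the cells gives $d_3=\bar N$ and $d_4=1+u$.

The second homotopy group of the 2-skeleton is $\ker d_2=(1-t)\Lambda$. So the attaching map of the 3-cell is determined up to homotopy by $d_3$, and this defines $K$. Finally, $\pi_2(K)=(1-t)\Lambda/(1-t)M\Lambda\cong\Omega$.
\end{proof}

The homology of $C(u)$ is $\Z$, $0$, $\Omega$, $0$, $\Z^w$ in degrees $0,\dots,4$. Here $\Z^w=\Lambda/(1+u)$, and $H_4$ is generated by $\bar Ne^4$. Whitehead's sequence \cite{Whi} for the universal cover of $K$ is
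\begin{equation}\label{eq:whitehead}
0\to\Gamma(\Omega)\to\pi_3(K)\to H_3(\widetilde K)\to0 ,
\end{equation}
where $\Gamma(\Omega)$ is the group of symmetric tensors in $\Omega\otimes_\Z\Omega$.

\begin{lemma}\label{lem:gamma}
The group $\Z^w\otimes_\Lambda\Gamma(\Omega)$ is torsion-free.
\end{lemma}

\begin{proof}
We have $\Gamma(\Omega)=\Gamma(R)\oplus\Gamma(\sigma R)\oplus(R\otimes\sigma R)$. The element $\sigma$ exchanges the first two summands, and acts on the third by the flip of the two factors. Writing $G=\langle s\rangle$, we obtain
\[\Z^w\otimes_\Lambda\Gamma(\Omega)\cong\Gamma(R)_G\ \oplus\ (R\otimes R)_G/(1+\text{flip}).\]
The map $x\otimes y\mapsto\bar xy$ identifies $(R\otimes R)_G$ with $R$, and turns the flip into conjugation. Since $n$ is odd, conjugation permutes the basis $s,\dots,s^{n-1}$ of $R$ freely. The second summand is therefore free abelian.

After inverting $2$, the group $\Gamma(R)_G$ is a summand of $(R\otimes R)_G\cong R$, so it has no odd torsion. After inverting $n$, it is a summand of $\Gamma(R)$, so it has no 2-torsion.
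\end{proof}

\begin{proposition}\label{prop:she}
Any two manifolds $X$, $X'$ as in Theorem \ref{thm:top} are simple homotopy equivalent.
\end{proposition}

\begin{proof}
Replace $X$ and $X'$ by $K\cup_\theta e^4$ and $K\cup_{\theta'}e^4$, with chain complexes $C(u)$ and $C(u')$.

\vspace{2mm}
\noindent\textbf{Step 1: matching the chain complexes.}
Write $u'=u^m$ with $m>0$ prime to $2n$, and let $v=1-u+u^2-\dots+u^{m-1}$. Then $v(1+u)=1+u'$. Since $v$ has augmentation $1$, the element $v-1$ lies in $\pi_2$ of the 2-skeleton. Hence there is a cellular map $f\colon K\to K$ that is the identity on the 1-skeleton and multiplies 2-chains and 3-chains by $v$. It extends to a map
\[F\colon X\to P:=K\cup_{f_*\theta}e^4\]
that is the identity on 4-chains. The chain complex of $P$ is $C(u')$.

The elements $1+u$ and $1+u'$ generate the same ideal, whose annihilator is $(\bar N)$. So $v$ is invertible modulo $\bar N$, and in particular in $\Omega$. It follows that $F$ is a homotopy equivalence. For every character $\psi$ we have $\psi(v)\ne0$, so the torsion of $F$ at $\psi$ is $\psi(v)/\psi(v)=1$. Thus $F$ is simple.

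\vspace{2mm}
\noindent\textbf{Step 2: matching the intersection forms.}
Now $P$ and $X'$ are simple Poincar\'e complexes with the same based chain complex $C=C(u')$. Cap product with the twisted fundamental class $[e^4]$ gives two simple equivalences $\varphi,\varphi'\colon C^{4-*}\to C$. The self-equivalence $h=\varphi'\varphi^{-1}$ of $C$ is simple, and it induces the identity on $H_0$ and $H_4$. On $H_2\cong\Omega$ it is multiplication by a unit $y$.

At the characters $1$ and $w$, the complex $C$ has homology only in degree $0$ and $4$, respectively. At the other characters it has homology only in degree $2$. So the torsion of $h$ takes the value $1$ at $1$ and $w$, and the value $\psi(y)$ at every other $\psi$. This torsion lies in $\pm\pi$. Its values at $1$ and $w$ force it to be a power of $s$, and hence $y=s^i$ for some $i$.

Both intersection forms are nondegenerate and hermitian, so $y=\bar y$. Then $y^2=1$. As $y$ has odd order, $y=1$. The universal covers of $P$ and $X'$ therefore have the same cup product form on $H^2(\widetilde K)$.

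\vspace{2mm}
\noindent\textbf{Step 3: matching the attaching maps.}
By \eqref{eq:whitehead}, the difference $\omega=f_*\theta-\theta'$ lies in $\Gamma(\Omega)$. The Whitehead boundary map $H_4\to\Gamma(\Omega)$ sends the fundamental class of the universal cover to its cup product form \cite{Whi}. For $P$ and $X'$ these images are $\bar Nf_*\theta$ and $\bar N\theta'$. By Step 2, $\bar N\omega=0$.

In $\Z^w\otimes_\Lambda\Gamma(\Omega)$, the element $\bar N$ acts as multiplication by $2n$. By Lemma \ref{lem:gamma}, the class of $\omega$ vanishes there. That is, $\omega=(1+u')\xi$ for some $\xi\in\Gamma(\Omega)$. Alter the identity map of $K$ on the 3-cell by $-\xi\in\pi_3(K)$. The resulting map is the identity on chains, and sends $f_*\theta$ to $f_*\theta-(1+u')\xi=\theta'$. It extends to a simple homotopy equivalence $P\to X'$.
\end{proof}

The next lemma is an instance of Wall's method for computing surgery groups. We include the calculation.

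\begin{lemma}\label{lem:L}
The surgery obstruction group $L_5^s(\pi,w)$ is zero.
\end{lemma}

\begin{proof}
We use Wall's groups $L_*^U(A)$ of based forms of even rank, where $U\subset K_1(A)$. Write $L^S$ for $U=0$ and $L^K$ for $U=K_1(A)$. The following standard facts can be found in \cite{Wal74,Wal76}; see also \cite{HT}.
\begin{itemize}
\item $L^S_*$ and $L^K_*$ respect finite products. Both vanish for a product of two rings exchanged by the involution, and $L^K_*$ vanishes for a finite field with nontrivial involution.
\item Changes of $U$ are measured by Tate cohomology, through the Rothenberg sequence.
\item For a $\widehat\Z_2$-order, $L^K_*$ is unchanged on dividing by the radical.
\item If $SK_1$ vanishes for $\Z\pi$ and its completions, there is a Mayer--Vietoris sequence in $L^S_*$ for the rings $\Z\pi$, $\widehat\Z\pi$, $\mathbb Q\pi$ and $\widehat{\mathbb Q}\pi$.
\end{itemize}

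Whenever $2$ is invertible, the involution exchanges the idempotents $(1\pm\sigma)/2$. So the rational terms and the odd completions contribute nothing, and $L_*^S(\Lambda)\cong L_*^S(\widehat\Z_2\pi)$. We have
\[\widehat\Z_2\pi=\widehat\Z_2[\sigma]\times A,\qquad A=\widehat\Z_2\otimes\Omega .\]
Let $J$ be the radical of $A$. Then $A/J=R/2R$ is a product of finite fields of characteristic two. It contains the element $x=s+\dots+s^{(n-1)/2}$, which satisfies $x+\bar x=1$. Hence no factor is preserved with trivial involution, and $L^K_*(A)=0$.

The same element shows that each $J^i/J^{i+1}$ has trivial Tate cohomology. Since $A$ is complete and $(A/J)^\times$ has odd order, the group $K_1(A)=A^\times$ has trivial Tate cohomology too. Thus $L^S_*(A)=0$, and the projection $\pi\to\langle\sigma\rangle$ induces an isomorphism on $L^S_*$ of the integral group rings.

The projection $\pm\pi\to\pm\langle\sigma\rangle$ has kernel of odd order, so it is an isomorphism on Tate cohomology. We therefore get an isomorphism for the decoration by trivial units as well. The group $L^s_5$ is the quotient of this last group by the class of the automorphism interchanging the basis vectors of a hyperbolic plane. Hence $L_5^s(\pi,w)\cong L_5^s(\Z/2,-)$, which is zero by \cite[Theorem 13A.1]{Wal99}.
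\end{proof}

Now let $f\colon X\to X'$ be a simple homotopy equivalence. Each group $H^i(X';\Z/2)$, $0\le i\le4$, has order two. The character $w$ does not lift to $\Z/4$, so $w_1^2\ne0$, and then $w_1^4\ne0$ by duality.

The normal invariant of $f$ is determined by classes $k\in H^2(X';\Z/2)$ and $l\in H^4(X';\Z)\cong\Z/2$; see \cite{KT01}. Its Arf--Kervaire obstruction is $\langle w_1^2k,[X']\rangle$ by the Sullivan--Wall formula \cite[\S13B]{Wal99}. This obstruction vanishes because $f$ is a homotopy equivalence, so $k=0$. When $k=0$, the reduction of $l$ modulo $2$ is the difference of the Kirby--Siebenmann invariants \cite{KT01}. Both manifolds are smooth, so $l=0$.

Thus $f$ is normally bordant to the identity. Topological surgery and the $s$-cobordism theorem hold in this dimension for finite fundamental groups \cite{FQ}. By Lemma \ref{lem:L}, $X$ and $X'$ are $s$-cobordant, and so homeomorphic. This completes the proof of Theorem \ref{thm:top}. \qed

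\section{A fixed point formula for the bordism class}\label{sec:pin}

In this section, we describe the Fintushel--Stern construction and show how to compute $\eta$ for the resulting manifolds.

\begin{definition}
A circle action on a closed oriented 3-manifold $Y$ is \emph{odd} if every isotropy group is finite of odd order. The element $\tau=-1\in S^1$ then acts freely. If $Y=\partial B$ with $B$ compact and oriented, we write $B/\tau$ for the closed non-orientable manifold obtained by identifying each $y\in Y$ with $\tau y$.
\end{definition}

Equivalently, $B/\tau=B\cup Z(Y)$, where $Z(Y)=(Y\times[-1,1])/(\tau,-1)$ is a twisted interval bundle. Since $\tau$ is isotopic to the identity, the orientation cover of $B/\tau$ is the double of $B$.

All our actions have orbit space $S^2$. Such an action is classified by its rational Euler number $e$, together with the isotropy orders and slice weights of its exceptional orbits \cite{Orl}. If the isotropy orders $a_i$ are pairwise coprime, then they and $e$ determine the slice weights. When $e\neq0$ we have $|H_1(Y)|=|e|\prod a_i$.

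For coprime odd integers $a$ and $b$, let $D(a,b)$ be the unit ball in $\C^2$ with the action $(z_1,z_2)\mapsto(\zeta^az_1,\zeta^bz_2)$. We choose the sign of $e$ so that $e(\partial D(a,b))=1/ab$. If $b>0$, the boundary orbit $\{z_1=0\}$ has isotropy order $b$ and slice weight $a$ modulo $b$.

Suppose two oriented 4-manifolds have odd actions on their boundaries, and choose an orbit in each. If the orbits have equal isotropy orders and opposite slice weights, we can identify invariant solid torus neighborhoods of them by an equivariant orientation-reversing map. We call this \emph{gluing along orbits}. The two orbits disappear from the boundary, and the Euler numbers add. Free orbits can always be glued.

\begin{definition}
A \emph{tree of balls} is a connected manifold $W$ obtained from $D(a_1,b_1),\dots,D(a_m,b_m)$ by $m-1$ gluings along orbits. For any $B$ with an odd action on its boundary, $B_{j,k}$ denotes the result of gluing $j$ copies of $D(1,1)$ and $k$ copies of $D(1,-1)$ to $B$ along free orbits.
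\end{definition}

For odd $a$, let $\varepsilon(a)=\pm1$ according as $a\equiv\pm1\pmod4$.

\begin{proposition}\label{prop:eta}
Let $B$ be an oriented $\Z/2$-homology ball with an odd action on its boundary. Suppose $\partial B=\partial W$ as oriented manifolds with circle action, where $W$ is a tree of $m\le16$ balls $D(a_i,b_i)$. Then $B_{j,k}/\tau$ has a $\Pin^+$ structure whose bordism class is
\[\pm\Big(j-k+\sum_{i=1}^m\varepsilon(a_ib_i)\Big)\in\Z/16 .\]
\end{proposition}

\begin{proof}
The action on $D(a,b)$ lifts to its spin structure, because $a+b$ is even. An invariant solid torus has two spin structures. The action lifts to exactly one of them, since a free orbit is an odd multiple of the core. So the spin structures of the balls agree where they are glued. Thus $W$ and $W_{j,k}$ are spin, and the circle actions lift.

The manifold $B$ is spin, and its boundary has a unique spin structure. Hence $B\cup-W$ is closed and spin. Its second Betti number is $m-1<16$, so its signature is zero by Rokhlin's theorem. The spin structure on $B$ extends over the balls added in $B_{j,k}$, just as it does for $W$. So $Q=B_{j,k}\cup-W_{j,k}$ is spin. It is obtained from $B\cup-W$ by surgeries on circles, and so it also has signature zero. Therefore $Q$ is spin null-bordant.

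The involution $(\tau,-1)$ of $W_{j,k}\times[-1,1]$ has one fixed point for each ball, at its center. Remove invariant open 5-balls around these points, and let $U_0$ be the quotient. Its boundary consists of $W_{j,k}\cup Z(\partial W_{j,k})$ and one copy of $\RP^4$ for each ball. Glue $U_0$ to $Q\times[0,1]$ along $W_{j,k}\times\{1\}$. This gives a 5-manifold $U$ with
\[\partial U=Q\ \sqcup\ (B_{j,k}/\tau)\ \sqcup\ \bigsqcup\RP^4 .\]

We next give $U$ a $\Pin^+$ structure. Let $E$ be the principal $\Spin(4)$-bundle of $W_{j,k}$, and let $\tilde\tau$ be the lift of $\tau$ given by the circle action. Then $\tilde\tau^2=1$. Use the Clifford algebra of $\mathbb R^5$ with $e_i^2=1$. Since $e_5$ commutes with $\Spin(4)$, the formula
\[[x,g]\mapsto[\tilde\tau x,e_5g]\]
defines an involution of $E\times_{\Spin(4)}\Pin^+(5)$ over $W_{j,k}\times[-1,1]$ which covers the derivative of $(\tau,-1)$. The quotient is a $\Pin^+$ structure on $U_0$. Along $W_{j,k}$ it agrees with the spin structure of $Q$, so it extends over $U$.

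At the center of $D(a,b)$, in an oriented frame, the lifted involution is multiplication by
\[\exp\Big(\frac\pi2(a\,e_1e_2+b\,e_3e_4)\Big)e_5=\varepsilon(ab)\,e_1e_2e_3e_4e_5 .\]
The two possible signs give the two $\Pin^+$ structures on the link $\RP^4$, which represent opposite classes $\pm1$. The classes of the components of $\partial U$ add to zero, and the formula follows.
\end{proof}

\begin{remark}
As a check, the Brieskorn sphere $\Sigma(3,5,19)$ bounds a tree of nine balls, with weights
\[(-1,3);\quad(-5,3),(-1,3);\quad(19,15),(15,11),(11,7),(7,3),(-1,3);\quad(1,1).\]
Every product is $1$ modulo $4$. For a contractible $B$ with this boundary, Proposition \ref{prop:eta} gives $\eta(B/\tau)=\pm9$. This recovers the exotic $\RP^4$ of \cite{FS}.
\end{remark}

\section{Some trisections from doubly pointed diagrams}\label{sec:examples}

In this section, we give a way to write down trisections of manifolds of the form $B/\tau$, and then construct our examples.

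\subsection{Real blow-ups}

Let $\D=(F;\alpha,\beta,\gamma;z,w)$ consist of a closed oriented surface of genus $g$, three cut systems, and two points $z,w$ off the curves. Each cut system determines a handlebody containing a trivial arc from $z$ to $w$. Each pair of cut systems thus determines a knot in a closed 3-manifold. When these are unknots in connected sums of copies of $S^2\times S^1$, one has the doubly pointed trisection diagrams of \cite{MZ18}. We need a different condition.

\begin{definition}
The diagram $\D$ is \emph{odd} if each of its three knots has a solid torus as exterior, and the three ambient manifolds have first homology of odd orders $a_1,a_2,a_3$.
\end{definition}

Let $F_0$ be $F$ with small open disks about $z$ and $w$ removed.

\begin{proposition}\label{prop:blowup}
An odd diagram $\D$ of genus $g$ gives a compact oriented 4-manifold $B(\D)$, with an odd action on its boundary, such that:
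\begin{enumerate}
\item[(a)] $B(\D)$ is obtained from $F_0\times D^2$ by attaching 2-handles along copies of the curves of $\alpha$, $\beta$ and $\gamma$;
\item[(b)] the orbit space is a sphere, all orbits are free apart from three with isotropy orders $a_1,a_2,a_3$, and a component of $\partial F_0$ is a free orbit;
\item[(c)] $B(\D)/\tau$ has a $(g+1;1)$-trisection.
\end{enumerate}
\end{proposition}

\begin{proof}
The $i$th knot is the core of a Heegaard solid torus in a lens space, which may be $S^3$. So it is the boundary of a pair $(B^4,\{z_2=0\})/\Z_{a_i}$, where $\Z_{a_i}$ acts linearly and freely away from the origin.

Glue these three pairs along the three handlebodies, as one does to build a trisected manifold. We obtain an oriented orbifold $P$ containing a 2-sphere $S$ that passes through the three cone points. Let $B(\D)$ be the exterior of $S$, and let the circle act on its boundary by rotating the normal disks of $S$. This gives (b).

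The exterior of the trivial arc in the $\alpha$ handlebody is $F_0\times I$ with 2-handles attached along $\alpha$, and likewise for $\beta$ and $\gamma$. Each cone contributes only a collar to $B(\D)$. This gives (a).

The manifold $B(\D)/\tau$ is the real blow-up of $P$ along $S$, in which each normal disk is replaced by a M\"obius band. We look at each piece in turn.
\begin{itemize}
\item The blow-up of $B^4$ along $\{z_2=0\}$ is a non-orientable $B^3$-bundle over $\RP^1$. Since $a_i$ is odd, $\Z_{a_i}$ acts freely on $\RP^1$. So each cone becomes $B^3\ttimes S^1$.
\item The blow-up of a 3-ball along a trivial arc is a solid Klein bottle. So each genus $g$ handlebody becomes a non-orientable handlebody of genus $g+1$.
\item The common boundary of these handlebodies is $F$ blown up at $z$ and $w$.
\end{itemize}
This proves (c).
\end{proof}

\begin{example}\label{ex:rp4}
The pair $(\CP^2,\CP^1)$ has a doubly pointed diagram of genus one \cite{MZ18}. This diagram and its mirror image are odd, with all $a_i=1$. We label them $\D_+$ and $\D_-$ so that $B(\D_\pm)=D(1,\pm1)$. In either case the quotient is $\RP^4$.

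Given any odd diagram $\D$, we can form a connected sum $\D\#\D_\pm$ by removing a disk about one marked point of each and gluing. This adds an unknot in $S^3$ to each of the three knots, so the sum is odd. It replaces $(P,S)$ by a connected sum of pairs, and so glues $D(1,\pm1)$ to $B(\D)$ along a free orbit. Thus $B(\D)_{j,k}/\tau$ has a $(g+j+k+1;1)$-trisection.
\end{example}

\subsection{The manifolds $X_n$ and $R_n$}

Fix a positive integer $r\equiv1\pmod4$, and put
\[p=2r+1,\qquad q=3r+2,\qquad n=4r+3 .\]
These numbers are odd, and $n$ runs over the positive integers congruent to $7$ modulo $16$. The first case is $(p,q,n)=(3,5,7)$. We have
\begin{equation}\label{eq:pqn}
2q-3p=1,\qquad n-2p=1,\qquad n+p-2q=0,\qquad n<p+q .
\end{equation}

\begin{example}[The manifold $X_n$]\label{ex:X}
Let $f(x,y)=px+qy$. On the torus $\mathbb R^2/\Z^2$, consider the simple closed curves
\[\alpha=\{x\in\Z\},\qquad\beta=\{y\in\Z\},\qquad\gamma=\{f\in\Z+\tfrac12\}.\]
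Choose generic points $z,w$ in the open unit square with $f(z)$ close to $0$ and $f(w)$ close to $n$. This is possible because $n<p+q$. Call the resulting diagram $\D_n$.

We claim that $\D_n$ is odd. The pairs $(\alpha,\beta)$, $(\beta,\gamma)$, $(\gamma,\alpha)$ describe lens spaces of orders $1$, $p$, $q$. The first knot is an unknot in $S^3$, since $z$ and $w$ lie in the same square. By \eqref{eq:pqn}:
\begin{itemize}
\item the segment from $z$ to $w-(2,0)$ misses $\beta$ and crosses $\gamma$ once;
\item the segment from $z$ to $w+(1,-2)$ misses $\gamma$ and crosses $\alpha$ once.
\end{itemize}
Both segments project to embedded arcs in the torus. Let $\delta$ be the first of these. Cutting the torus along $\gamma$ gives an annulus that $\delta$ does not separate. So $z$ and $w$ are also joined by an arc $\delta'$ missing $\gamma$ and the interior of $\delta$. The knot of $(\beta,\gamma)$ is isotopic to the simple closed curve $\delta\cup\delta'$. This curve meets $\gamma$ once, so it is isotopic to the core of the $\gamma$ solid torus. The same argument applies to $(\gamma,\alpha)$, which proves the claim.

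We define
\[B_n=B(\D_n),\qquad X_n=B_n/\tau .\]
By Proposition \ref{prop:blowup}, $X_n$ has a $(2;1)$-trisection.

The group $\pi_1(F_0)$ is free on $\alpha$, $\beta$, and a boundary loop $\mu$. The segment from $z$ to $w$ inside the square misses $\alpha$ and $\beta$, and crosses $\gamma$ exactly $n$ times in the same direction. So $\gamma=\mu^{\pm n}$ modulo $\alpha$ and $\beta$. Hence $\pi_1(B_n)=\Z/n$, generated by a free orbit. As $\chi(B_n)=1$, the manifold $B_n$ is a $\Z/2$-homology ball. Since it has no handles of index above two, $|H_1(\partial B_n)|=n^2$. We orient $B_n$, reflecting $\D_n$ if necessary, so that
\begin{equation}\label{eq:euler}
e(\partial B_n)=\frac{n^2}{pq}.
\end{equation}
\end{example}

\begin{example}[The manifold $R_n$]\label{ex:R}
Let $V=D^2\times S^1$, with the circle acting with weights $(1,n)$. Glue $D(1,1)$ to $V\times[0,1]$ along a free orbit in the interior of $V\times\{1\}$. This attaches a 2-handle along a curve that winds $n$ times around $V$. Call the result $B_n'$. It is a $\Z/2$-homology ball with fundamental group $\Z/n$. Its boundary has Euler number $1$, and has two exceptional orbits, of order $n$ and slice weights $1$ and $-1$. We define
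\[R_n=B_n'/\tau .\]

To find a handle decomposition, let $T=\partial V$ and write
\[\partial B_n'=V_0\cup(T\times[0,1])\cup V_1,\qquad V_0=V\times\{0\}.\]
The piece $V_1$ is Seifert fibered over a disk with one exceptional fiber, so it is an invariant solid torus. Each $V_i/\tau$ is a solid torus as well. The twisted interval bundles $Z(V_0)$ and $Z(V_1)$ are therefore copies of $B^3\ttimes S^1$. What remains of $R_n$ is
\[B_n'\cup(Z(T)\times[0,1])=\big((V\cup Z(T))\times[0,1]\big)\cup(\text{2-handle}),\]
and $V\cup Z(T)=\partial Z(V_0)$. So $R_n$ has one handle of each index.

The exterior of the attaching circle is the union along $T$ of $Z(T)$ and the $(n,1)$ cable space. The cable space is the exterior of the two-bridge link $T(2,2n)$, so it has a genus two Heegaard splitting. So does $Z(T)$, since removing a neighborhood of an interval fiber leaves a genus two handlebody. Amalgamating these along $T$ gives a splitting of genus three. By Proposition \ref{prop:handles}(b), $R_n$ has a $(3;1,2,1)$-trisection.
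\end{example}

\section{Exotic pairs}\label{sec:exotic}

In this section, we assemble the proofs of the first two theorems of the introduction.

\begin{theorem}\label{thm:main}
For every positive integer $n\equiv 7\pmod{16}$, there are closed, non-orientable 4-manifolds $X_n$ and $R_n$ with fundamental group $\Z/2n$ such that:
\begin{enumerate}
\item each has a handle decomposition with exactly one handle of each index;
\item they are homeomorphic, but are not diffeomorphic, even after connected sum with any number of copies of $S^2\times S^2$;
\item $X_n$ has trisection genus two, and $R_n$ has trisection genus at most three;
\item their orientation double covers are diffeomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the manifolds of Examples \ref{ex:X} and \ref{ex:R}. Statements (1) and (3) follow from those examples, Proposition \ref{prop:handles}(a), and \eqref{eq:bound}.

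The orientation covers are the boundaries of $B_n\times I$ and $B_n'\times I$. In $B_n\times I$, the 2-handles attached along $\alpha$ and $\beta$ cancel two of the three 1-handles. So both 5-manifolds are obtained from $S^1\times B^4$ by attaching one 2-handle along a circle of degree $n$. This circle is unique up to isotopy. Since $n$ is odd, its two framings are exchanged by the twist of $S^1\times B^4$ given by the nontrivial loop in $SO(4)$. This proves (4).

The common double cover has fundamental group $\Z/n$. The groups $\pi_1(X_n)$ and $\pi_1(R_n)$ are cyclic by (1), so both are $\Z/2n$. By Theorem \ref{thm:top}, $X_n$ and $R_n$ are homeomorphic. It remains to compute $\eta$.

\vspace{2mm}
\noindent\textbf{The invariant of $R_n$.}
Glue $D(1,n)$, $D(-1,n)$ and $D(1,1)$ along free orbits. The boundary has Euler number $\frac1n-\frac1n+1=1$, and has the same exceptional orbits as $\partial B_n'$. By Proposition \ref{prop:eta},
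\[\eta(R_n)=\pm\big(\varepsilon(n)+\varepsilon(-n)+1\big)=\pm1 .\]

\noindent\textbf{The invariant of $X_n$.}
We build a tree of seven balls.
\begin{itemize}
\item Glue $D(-p,r)$ to $D(1,r)$ along their orbits $\{z_1=0\}$. This is allowed because $-p+1\equiv0\pmod r$.
\item Glue $D(-q,3)$ to $D(-1,3)$ along their orbits $\{z_1=0\}$. This is allowed because $-q-1\equiv0\pmod3$.
\item Join these two manifolds and three copies of $D(1,1)$ along free orbits.
\end{itemize}
The boundary of the result $W$ has two exceptional orbits, of orders $p$ and $q$. Its Euler number is
\[-\frac1{pr}+\frac1r-\frac1{3q}-\frac13+3=\frac2p-\frac{r+1}q+3=\frac{16r^2+24r+9}{pq}=\frac{n^2}{pq}.\]
Since $p$ and $q$ are coprime, \eqref{eq:euler} shows that $\partial W=\partial B_n$ as oriented manifolds with circle action. The seven products of weights are
\[-pr,\quad r,\quad -3q,\quad -3,\quad 1,\quad 1,\quad 1 .\]
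We have $r\equiv q\equiv1$ and $p\equiv3\pmod 4$, so all seven are $1$ modulo $4$. By Proposition \ref{prop:eta},
\[\eta(X_n)=\pm7 .\]
As $7\not\equiv\pm1\pmod{16}$, this proves (2).
\end{proof}

\begin{theorem}\label{thm:three}
For every $g\ge3$, there is an exotic pair with fundamental group $\Z/2$ in which both manifolds have trisection genus $g$. For $g=3$, each of $S^2\ttimes\RP^2$ and $\RP^4\#_{S^1}\RP^4$ belongs to such a pair.
\end{theorem}

\begin{proof}
Choose $j\ge1$ and $k\ge0$ with $j+k=g-1$ and $j-k\not\equiv4\pmod8$. For instance, one can take $j-k\in\{0,1\}$. Let
\[Z=D(1,1)_{j-1,k}/\tau,\qquad Z'=(B_7)_{k,j-1}/\tau .\]
By Example \ref{ex:rp4}, both have $(g;1)$-trisections. So both have Euler characteristic $g-1$, and by \eqref{eq:bound} both have trisection genus $g$.

At least one ball has been glued to $B_7$ along a free orbit, and this kills $\pi_1(B_7)$. Thus $Z$ and $Z'$ are quotients of simply connected manifolds, with simply connected orientation covers. Both have fundamental group $\Z/2$. Apply Proposition \ref{prop:eta} with $W=D(1,1)$ for $Z$, and with the tree of seven balls above for $Z'$. We find that both have $w_2=0$, and
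\[\eta(Z)=\pm(j-k),\qquad\eta(Z')=\pm(7+k-j+1)=\pm\big(8-(j-k)\big).\]
These agree up to sign modulo $8$, so $Z$ and $Z'$ are homeomorphic by Theorem \ref{thm:HKT}. They do not agree up to sign modulo $16$, so $Z$ and $Z'$ are not diffeomorphic.

When $g=3$, the manifold $Z$ is the union of two copies of $\RP^4\setminus\nu(\RP^1)$. There are two such unions \cite[\S3]{MN}. For $(j,k)=(1,1)$ we get the double, which is $S^2\ttimes\RP^2$. For $(j,k)=(2,0)$ the invariant $\eta$ is different, so we get the other union, $\RP^4\#_{S^1}\RP^4$.
\end{proof}

We close with the case that our results leave open.

\begin{question}
Is there an exotic pair in which both manifolds have trisection genus two? In particular, does $R_7$ have a genus two trisection?
\end{question}

\end{document}
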